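\documentclass{amsart}
\newcommand{\freeprod}{{\ast_{i\in I}}G_i}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcounter{clause}
\newenvironment{parts}{\begin{list}{\textup{(\thetheorem.\theclause)}}%
{\usecounter{clause}\setlength{\leftmargin}{0.45in}\setlength{\labelwidth}{0.4in}}}%
{\end{list}}

\begin{document}

\title[Powers and Relators]{Powers and Relators in Free Products of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20E06; Secondary 20F05, 20F70}

\begin{abstract}
We bound the exponent with which an element can enter a finitely generated
subgroup of a free product of arbitrary groups. The method also yields a
Freiheitssatz for torsion-free factors, the torsion-free case of Gordon's
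conjecture, and a coherence theorem for one-relator products.
\end{abstract}

\maketitle

Comerford, Edmunds and Rosenberger \cite{CER} determined when a commutator
$[X,Y]$ in a free product is a power $V^m$. Apart from elements of the factors
and products of two involutions, they found that $m\le 6$. Behind this lies a
more general question: if a power of $V$ is any word in $r$ elements, how large
can the exponent be? In a free group the answer is $r-1$, by the solution of
Wise's $w$-cycles conjecture \cite{HW,LW17}. Here we take up the question for
arbitrary factors, and apply the answer to one-relator products.

Let $G=\freeprod$, and let $V\in G$ have least length $|V|$ in its conjugacy
class. We call $V$ {\em indivisible\/} if $|V|\ge2$ and $V$ is neither a proper
power nor a product of two involutions. We call $V$ {\em exceptional\/} if either
\begin{itemize}
\item[(E1)] $V$ lies in a subgroup generated by two conjugates of free factors, or
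\item[(E2)] $V$ is conjugate to $W(U)$, where $W(z)\in G_i*\langle z\rangle$ is
a cyclically reduced word in which $z^{\pm1}$ occurs at least twice, $U\in G$,
and $|U|\le|V|-2$.
\end{itemize}
Let $q$ be the least order exceeding $2$ of a finite subgroup of $G$, with
$q=\infty$ if there is none. Put $\sigma=2/(1-2/q)$ if $G$ has an involution, and
$\sigma=1/(1-2/q)$ otherwise. This constant occurs in \cite{DI}, and it is $1$
when $G$ is torsion-free.

\begin{theorem}\label{main}
Let $V\in G=\freeprod$ be indivisible, and let $H\le G$ be generated by $r$
elements. Suppose that $H\cap\langle V\rangle=\langle V^m\rangle$, where $m\ge1$,
and that this group is not a free factor of $H$. Then
\begin{parts}
\item\label{six} $m\le 6(r-1)$,
\item\label{two} $m<2\sigma(r-1)$, and
\item\label{one} $m\le r-1$ if $G$ is torsion-free and $V$ is not exceptional.
\end{parts}
\end{theorem}

The constant in (\ref{main}.\ref{six}) is best possible. It is attained when
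$G=\langle A,B~;~A^2=B^3=1\rangle$, $V=AB$ and $H=[G,G]$, which is the sixth power
found in \cite{CER}. By (\ref{main}.\ref{two}), we have $m=1$ whenever $r=2$ and
$G$ is torsion-free. This extends the theorem of Baumslag and Steinberg \cite{BS}
for two-variable words from free groups to torsion-free factors. The earlier
bounds known to us concern products of commutators and of conjugates of elements
of the factors \cite{DH,Chen,IK,BK}, or require orderability or local
indicability of the factors \cite{CL,HS}.

\begin{theorem}\label{frei}
Let $G=\freeprod$ with every $G_i$ torsion-free. If $V$ is not exceptional, then
every $G_i$ embeds in $G/\ncl{V}$.
\end{theorem}

The Freiheitssatz was known for locally indicable factors \cite{Br,Howie81} and,
by recent work of Chen and Lodha \cite{CL}, for left-orderable factors. Gordon
\cite{Gordon} conjectured that a free product of three nontrivial groups is never
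the normal closure of one element. Howie \cite{Howie02} proved this for cyclic
factors. It follows from \cite{CL} for left-orderable factors, and from the
announced solution of the Kervaire conjecture \cite{OpenAI} when some factor maps
onto the infinite cyclic group. Our proofs use none of these results.

\begin{corollary}\label{gordon}
A free product of three or more nontrivial torsion-free groups is not the normal
closure of one element.
\end{corollary}

A group is {\em coherent\/} if its finitely generated subgroups are finitely
presented.

\begin{theorem}\label{coherent}
Let $G=\freeprod$ with every $G_i$ coherent, let $V$ be indivisible, and let
$m\ge\min(7,2\sigma)$. Then $G/\ncl{V^m}$ is coherent. In particular, this holds
for every $m\ge2$ if the factors are torsion-free.
\end{theorem}

For free groups this is due to Louder and Wilton \cite{LW20} and to Wise
\cite{Wise}, and for locally indicable factors to Howie and Short \cite{HS}; see
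\cite{JL} for one-relator groups without torsion. For general factors, the method
of \cite{MPW} requires $m$ to grow with $|V|$.

We have not been able to remove the exceptional elements from
(\ref{main}.\ref{one}) or from Theorem \ref{frei}. With only two factors every
element is exceptional. Thus Levin's conjecture, that every nontrivial equation
over a torsion-free group has a solution in a larger group, is not settled here.

The sharp results cited above rest on an order on the group. We replace the order
by a chain of partitions, which is the principal sequence of partitions of a
submodular function studied by Narayanan \cite{Nar}. Submodular functions on
Stallings graphs are used, together with orders, by Shomroni and Ta Shma
\cite{ST}.

We now fix notation. Let $T$ be the Bass--Serre tree with a vertex for each
element of $G$ and each coset $gG_i$, and an edge from $g$ to $gG_i$. Edge
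stabilizers are trivial, and no edge has its ends in the same orbit. If a group
$A$ acts on a set $X$ with finitely many orbits, we put $\|X\|=\sum 1/|A_x|$,
summed over orbit representatives, with $1/\infty=0$. Passing to an equivariant
quotient of $X$ does not increase $\|X\|$. For a finite graph of groups $Y$ with
trivial edge groups and vertex groups $A_y$, we put
\[
\xi(Y)=|EY|-\sum_y\frac1{|A_y|}
=\sum_y\Bigl(\frac{\operatorname{val}(y)}2-\frac1{|A_y|}\Bigr).
\]

Let $V$ be indivisible. Its axis $\ell\subset T$ has stabilizer
$\langle V\rangle$, and $C=\langle V\rangle\backslash\ell$ is a circle with
$\tau=2|V|$ edges. A {\em line\/} is a translate of $\ell$, and $\Lambda(x)$ is
the set of lines through a vertex or edge $x$. The stabilizer $G_x$ acts freely on
$\Lambda(x)$ with finitely many orbits. A vertex on a line $\lambda$ is incident
with two edges $e$ for which $\lambda\in\Lambda(e)$.

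A {\em system of degree $N\ge1$\/} over a subgroup $H$ assigns a finite set
$S(x)\subset H\backslash G$ to each vertex and edge $x$ of $\ell$, in such a way
that
\[
S(Vx)=S(x)V^{-1},\qquad |S(e)|=N,\qquad S(e)\subset S(v)
\]
for each edge $e$ and each end $v$ of $e$. Its {\em defect\/} is
$\varepsilon=\sum_v(|S(v)|-N)$, summed over the vertices of $C$. The cells $sx$
with $s\in S(x)$ form a finite subgraph $Y$ of the graph of groups
$H\backslash T$. A system of defect $0$ is a family of closed paths in
$H\backslash T$ reading powers of $V$, with total exponent $N$. Positive defect
allows paths that do not close up.

For $\lambda=g\ell\in\Lambda(x)$, put $S_\lambda(x)=S(g^{-1}x)g^{-1}$. For
$J\subset\Lambda(x)$, put $S_J(x)=\bigcup_{\lambda\in J}S_\lambda(x)$ and
$h_x(J)=|S_J(x)|$. The cells of $Y$ over $x$ correspond to the $G_x$-orbits in
$S_{\Lambda(x)}(x)$, so
\begin{equation}\label{xi}
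\xi(Y)=\sum_e h_e(\Lambda(e))-\sum_v\|S_{\Lambda(v)}(v)\|.
\end{equation}
Here and below, $\sum_e$ and $\sum_v$ run over representatives of the $G$-orbits
of edges and vertices that meet $\ell$. An edge $se$ of $Y$ is {\em free\/} if $s$
lies in only one $S_\lambda(e)$, that is, if the paths of the system traverse it
only once. We write $f$ for the number of free edges.

Two published results will be needed in the torsion-free case.

\begin{lemma}[Louder and Wilton \cite{LW17}]\label{stack}
An immersed loop in a graph $X$ that is not a proper power lifts to an embedding
of the circle in $X\times\mathbf R$.
\end{lemma}

\begin{lemma}[Klyachko \cite{Kl}; Forester and Rourke \cite{FR}]\label{uni}
If $A$ is torsion-free and $W\in A*\langle z\rangle$ has exponent sum $\pm1$ in
$z$, then $(A*\langle z\rangle)/\ncl{W}$ contains $A$ and is torsion-free.
\end{lemma}

Our first estimate is a direct count.

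\begin{lemma}\label{arcs}
Every system of defect $0$ satisfies $N\le6\xi(Y)+f$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{arcs}]
Here $S(x)=S$ does not depend on $x$. Call the $G$-orbit of a reduced path of two
edges a {\em turn}. Since edge stabilizers are trivial, a reduced path is
determined up to translation by its sequence of turns. The sequence along $\ell$
therefore has least period $\tau$. Choose an edge $p$ of $\ell$, oriented along
$\ell$, at which the lexicographically least period $P$ begins. This is a Lyndon
word, so no proper nonempty prefix of $P$ is also a suffix.

Let $\widetilde Y$ be the union of the lines $g\ell$ with $Hg\in S$, and mark the
oriented edges $gp$ with $Hg\in S$. There are $N$ orbits of marked edges under
$H$, and at most $f$ of them lie over free edges. An {\em arc\/} is a maximal
segment of $\widetilde Y$ whose interior vertices have degree two. Each of our
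lines that contains an edge of an arc contains the whole arc.

Two distinct lines share at most $\tau$ edges. Otherwise suitable generators of
their stabilizers would agree on an edge, and so be equal. Hence a marked edge
that is not over a free edge lies in an arc of at most $\tau$ edges. This arc
contains no second marked edge with the same direction, since the turns between
the two would form a proper prefix and suffix of $P$.

Thus $N-f$ is at most the number of orbits of finite oriented arcs. Each such arc
begins at a vertex of degree at least three. So $N-f\le\sum\operatorname{val}(y)$,
summed over the vertices of $Y$ with $\operatorname{val}(y)|H_y|\ge3$. Each of
these vertices contributes at least $\operatorname{val}(y)/6$ to $\xi(Y)$, and
the other vertices contribute $0$.
\end{proof}

For the finer estimates, fix a system and a real number $t>0$. A finite nonempty
set $J\subset\Lambda(x)$ is {\em $t$-strong at $x$\/} if
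\[
h_x(J)-t\le\sum_j\bigl(h_x(J_j)-t\bigr)
\]
for every partition $\{J_j\}$ of $J$. Singletons are strong. A $t$-strong set is
$u$-strong for $u\le t$. A set that is $t$-strong at an edge is $t$-strong at both
of its ends, because $\sum_j h_x(J_j)-h_x(J)$ does not decrease when the sets
$S_\lambda$ grow.

Suppose that $J$ is $t$-strong and is covered by disjoint finite sets $B_j$, each
of which meets $J$. Then
\begin{equation}\label{merge}
h\Bigl(\bigcup_jB_j\Bigr)-t\le h(J)-t+\sum_j\bigl(h(B_j)-h(B_j\cap J)\bigr)
\le\sum_j\bigl(h(B_j)-t\bigr).
\end{equation}
It follows that the union of two intersecting $t$-strong sets is $t$-strong. So the
maximal $t$-strong subsets of $\Lambda(e)$ form a partition $\cP_t(e)$.

This partition minimizes $\sum_J(h_e(J)-t)$ among all partitions of $\Lambda(e)$.
Indeed, the blocks of a minimizer are $t$-strong, and by (\ref{merge}) we may
coarsen a minimizer until every $t$-strong set lies in a block. The minimum is a
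continuous, piecewise linear function of $t$ with slope $-|\cP_t(e)|$. Hence
\begin{equation}\label{edge}
h_e(\Lambda(e))=\sum_{J\in\cP_t(e)}h_e(J)-t|\cP_t(e)|+\int_0^t|\cP_u(e)|\,du.
\end{equation}
As $t$ increases, the partitions are refined finitely many times, and they are
constant on intervals closed on the right. They are discrete for $t>N$.

At a vertex $v$, let $\cQ_t(v)$ be the partition of $\Lambda(v)$ generated by the
blocks of $\cP_t(e)$, for all edges $e$ at $v$. Let $\Gamma_t$ be the graph whose
edges are the pairs $(e,J)$ with $J\in\cP_t(e)$, and whose vertices are the pairs
$(v,B)$ with $B\in\cQ_t(v)$. Then $X_t=G\backslash\Gamma_t$ is a finite connected
graph of groups, obtained from the circle $C$ by identifying edges. Put
\[
a_t=\xi(X_t)=\sum_e|\cP_t(e)|-\sum_v\|\cQ_t(v)\|,
\]
\[
\xi_t=\sum_e\sum_{J\in\cP_t(e)}h_e(J)
-\sum_v\Bigl\|\bigsqcup_{B\in\cQ_t(v)}S_B(v)\Bigr\|.
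\]

\begin{lemma}\label{layers}
For every $t>0$ we have $\xi(Y)\ge\xi_t+\int_0^t(a_u-a_t)\,du$. In particular,
$\xi(Y)+\varepsilon\ge\int_0^\infty a_u\,du$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{layers}]
The second assertion is the case $t>N$, in which $a_t=0$ and
$\xi_t=-\varepsilon$. For the first, fix a vertex $v$, write $A=G_v$, and omit $v$
from the notation. By (\ref{xi}) and (\ref{edge}), it suffices to prove
\begin{equation}\label{vertex}
\|S_\Lambda\|\le\Bigl\|\bigsqcup_{B\in\cQ_t}S_B\Bigr\|-t\|\cQ_t\|
+\int_0^t\|\cQ_u\|\,du.
\end{equation}

Let $\cQ$ be an $A$-invariant partition of $\Lambda$. A class of $\cQ$ is finite
exactly when its stabilizer is finite. Let $\Lambda_\infty$ be the union of the
infinite classes, and put
\[
b_t(\cQ)=\|S_{\Lambda_\infty}\|+\sum_B\frac{h(B)-t}{|A_B|},
\]
summed over the orbits of finite classes. As a function of $t$, this has slope
$-\|\cQ\|$. Also
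\[
b_0(\cQ)\ge\|S_\Lambda\|,\qquad
b_t(\cQ)\le\Bigl\|\bigsqcup_{B\in\cQ} S_B\Bigr\|-t\|\cQ\|.
\]
We claim that
\begin{equation}\label{coarsen}
b_t(\cQ_t)\le b_t(\cQ)\quad\text{whenever $\cQ$ refines $\cQ_t$.}
\end{equation}
Given this, we obtain (\ref{vertex}) by lowering the parameter from $t$ to $0$ and
applying (\ref{coarsen}) each time the partition changes.

Call $(e,J)$ a {\em star\/} if $e$ is an edge at $v$ and $J\in\cP_t(e)$. Within a
finite class of $\cQ_t$, we merge the classes of $\cQ$ along one star at a time
and apply (\ref{merge}). Within the infinite classes the merging must be done in
an invariant way, and for this we use a random process.

Let $\Lambda'$ be a random union of classes of $\cQ$ that contains
$\Lambda_\infty$ and has an $A$-invariant law. Put
\[
\Phi(\Lambda')=\sum_s\frac{\Pr(s\in S_{\Lambda'})}{|A_s|}
+\sum_B\Pr(B\not\subset\Lambda')\,\frac{h(B)-t}{|A_B|},
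\]
summed over the orbits in $S_\Lambda$ and the orbits of finite classes of $\cQ$.
We begin with $\Lambda_\infty$, and add each finite class of $\cQ$ lying in an
infinite class of $\cQ_t$ independently with probability $\eta>0$. Then
$\Phi\le b_t(\cQ)+O(\eta)$, and each infinite class of $\cQ_t$ almost surely meets
$\Lambda'$.

We now enlarge $\Lambda'$ in rounds. Say that two stars {\em conflict\/} if they
meet a common finite class of $\cQ$. Each star conflicts with finitely many
others. In each round, give the stars fresh independent uniform labels. Select
each star that meets $\Lambda'$, is not contained in $\Lambda'$, and has a smaller
label than all the other stars with which it conflicts.

For each selected star $J$, add to $\Lambda'$ the remaining classes
$B_1,\dots,B_k$ that meet $J$. Put $J_0=J\cap\Lambda'$. Since $J$ is $t$-strong,
the number of elements that this adds to $S_{\Lambda'}$ is at most
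\[
h(J)-h(J_0)+\sum_j\bigl(h(B_j)-h(B_j\cap J)\bigr)\le\sum_j\bigl(h(B_j)-t\bigr).
\]
Each added class belongs to exactly one selected star. Taking expectations and
counting incidences over orbits, we see that $\Phi$ does not increase.

A star that stays eligible has a fixed positive chance of being selected in each
round. So each line in an infinite class of $\cQ_t$ is almost surely added at some
stage, and no other line is ever added. Passing to the limit, merging within the
finite classes, and letting $\eta\to0$ gives (\ref{coarsen}).
\end{proof}

\begin{lemma}\label{bounds}
Let $V$ be indivisible. Then for every system,
\begin{parts}
\item\label{weak} $(1+1/\tau)N\le2\sigma(\xi(Y)+\varepsilon)+f$, and
\item\label{sharp} $N\le\xi(Y)+\varepsilon$, provided that $f=0$, $G$ is
torsion-free, and $V$ is not exceptional.
\end{parts}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bounds}]
Every vertex of $\Gamma_t$ has degree at least two, so $a_t\ge0$. If some
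$\cP_t(e)$ is not discrete, then two distinct lines overlap in $\Gamma_t$. They
part at a vertex of degree at least three, and so $a_t>0$. If $X_t$ has first
Betti number $b$ and vertex groups $A_y$, then
\begin{equation}\label{kurosh}
a_t=b-1+\sum_y\bigl(1-1/|A_y|\bigr).
\end{equation}
A nonzero term of the sum is at least $1-1/q$, or else is $1/2$ and comes from an
involution of $G$. Thus $a_t>0$ implies $a_t\ge1/\sigma$.

Fix an edge $e$ of $\ell$, and let $k=|\Lambda(e)|$. Since $G\backslash T$ is a
tree, $2\le k\le\tau$. Counting with multiplicity gives
$h_e(\Lambda(e))\le(kN+f)/2$. If $\cP_t(e)$ is discrete, then
$k(N-t)\le h_e(\Lambda(e))-t$, and so
\[
t\ge\frac{kN-f}{2(k-1)}\ge\frac{(1+1/\tau)N-f}2.
\]
For smaller $t$ we have $a_t\ge1/\sigma$. Lemma \ref{layers} now gives
(\ref{bounds}.\ref{weak}).

Assume the hypotheses of (\ref{bounds}.\ref{sharp}). Then $a_t$ is a positive
integer for $t\le N/2$. If $a_t\ge2$ for all these $t$, we are done by Lemma
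\ref{layers}. Otherwise there is a $t_0\in[0,N/2)$ such that $a_u\ge2$ for
$0<u\le t_0$, while $a_t=1$ for $t$ slightly larger than $t_0$. We shall show that
for such $t$,
\begin{equation}\label{inner}
\xi_t+\varepsilon\ge N-t.
\end{equation}
Lemma \ref{layers} then gives $\xi(Y)+\varepsilon\ge N-t+t_0$, and we let
$t\to t_0$.

We first construct a {\em stacking\/} of $\Gamma_t$. By this we mean a
$G$-invariant choice of linear order on each block $J$ and each class $B$, such
that the order on an edge of $\Gamma_t$ is the restriction of the order on each of
its ends. By (\ref{kurosh}), $X_t$ has $2-b$ nontrivial vertex groups. Its other
vertices have valence at least two. The natural map $\pi_1X_t\to G$ carries the
loop $C$ to a conjugate of $V$, and embeds each vertex group in a conjugate of a
factor.

\subsection*{Case $b=0$}
Here $V$ satisfies (E1), contrary to hypothesis.

\subsection*{Case $b=2$}
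Here $X_t$ is an ordinary graph, and $C$ is an immersed loop in it. This loop is
not a proper power, because $V$ is not. Lemma \ref{stack} provides the stacking.

\subsection*{Case $b=1$}
Here $X_t$ is a cycle with a tail, possibly of length zero, that ends at the one
vertex $y$ with a nontrivial group. After conjugation we may suppose that $y$ is
represented by the vertex $v=G_i$ of $T$. We have
$\pi_1X_t=A_y*\langle z\rangle$, where $z$ runs along the tail, once around the
cycle, and back. The loop $C$ reads a cyclically reduced word $W(z)$.

Suppose that $z^{\pm1}$ occurs at least twice in $W$. Then the path $z$ is shorter
than $C$, so its image $U\in G$ moves $v$ a distance less than $2|V|$. We may
delete from $U$ any initial and final letter in $G_i$, absorbing these letters
into $W$. Then $U$ moves $v$ a distance $2|U|+2$. So $V$ satisfies (E2), again
contrary to hypothesis.

Thus $C$ goes once around the cycle. Since the partitions are not all discrete,
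the tail has positive length, and $C$ traverses it once in each direction. Along
the tail, place the line directed toward $y$ above the line directed away from
$y$. A class over $y$ is a doubly infinite chain of lines, since $A_y$ is infinite
cyclic. Our rule puts each line of the chain above the next, so it extends to an
invariant linear order. Off the tail, all blocks and classes are singletons. This
completes the construction of the stacking.

\medskip

For a cell $x$ of $\ell$, let $\nu(x)$ be the number of elements of $S(x)$ that
lie in no $S_\mu(x)$ with $\mu$ above $\ell$ in its block or class at $x$. This is
a function on $C$, and its sum over the edges of $C$ is the first term of $\xi_t$.
An element of $S_B(v)$ with finite stabilizer in the stabilizer of $B$ lies in
$S_\mu(v)$ for only finitely many $\mu\in B$, and one of these is highest. So the
sum of $\nu$ over the vertices of $C$ is at least the term subtracted in $\xi_t$.
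Finally, $\nu(v)\le\nu(e)+|S(v)|-N$ for each of the two edges $e$ at $v$. Summing
around the circle gives
\[
\xi_t+\varepsilon\ge\max_e\nu(e)-\min_e\nu(e)=N-\min_e\nu(e).
\]
The same holds for the reversed stacking.

Fix an edge $e$. For $J\in\cP_t(e)$, let $c(J)$ be the number of elements of
$S_J(e)$ that also lie in $S_{J'}(e)$ for another block $J'$. Comparing $\cP_t(e)$
with the partition that has one block, we get
\[
\sum_Jc(J)\le2\Bigl(\sum_Jh_e(J)-h_e(\Lambda(e))\Bigr)\le2t\bigl(|\cP_t(e)|-1\bigr).
\]
So some block $J$ has $c(J)<2t\le N$. Since $f=0$, it has at least two lines.

Consider the elements of $S_J(e)$ that belong, within $J$, only to the lowest
line, and those that belong only to the highest line. These two sets are disjoint.
Since $f=0$, all their elements are counted by $c(J)$. So one of them has fewer
than $t$ elements. For the stacking or its reverse, therefore,
$\min_e\nu(e)<t$. This proves (\ref{inner}).
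\end{proof}

The last lemma turns these estimates into statements about a normal closure.

\begin{lemma}\label{open}
Let $V$ be indivisible and let $m\ge1$. Suppose that every system with $f=0$
satisfies $N\le m(\xi(Y)+\varepsilon)$. Then every $G_i$ embeds in
$G/\ncl{V^m}$, and $V$ has order $m$ there. The hypothesis holds whenever
$m\ge2\sigma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{open}]
The last sentence follows from (\ref{bounds}.\ref{weak}). Put $R=V^m$. Call a
subgroup {\em good\/} if it acts freely on $T$ and has a finite free basis
consisting of conjugates of $R$. To embed the factors, it suffices to show that
every subgroup generated by finitely many conjugates of $R$ is good.

We use two remarks about a connected graph $Z$ with closed paths
$\gamma_1,\dots,\gamma_k$, suitable conjugates of which form a basis of $\pi_1Z$.
First, an edge on none of these paths separates $Z$. Second, suppose that an edge
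$d$ is traversed just once in all, by $\gamma_j$. Then $\pi_1(Z-d)$ is generated
by $k-1$ conjugates of the other paths, as we see by applying the retraction that
kills $\gamma_j$.

Let $n$ be least such that some subgroup $H^*=\langle R_1,\dots,R_n\rangle$, with
$R_j=g_jRg_j^{-1}$, is not good. Then $n\ge2$, and
$H=\langle R_1,\dots,R_{n-1}\rangle$ is good. By the choice of $n$, the rank of
$H$ is $n-1$ and $R_n\notin H$. So $R_1,\dots,R_{n-1}$ is a basis of $H$.

Choose a vertex $v_0$ of $\ell$, and let $\gamma_j$ be the image in
$H\backslash T$ of the segment $g_j[v_0,Rv_0]$. For $j<n$ this is a closed path.
Let $Z$ be a finite connected subgraph containing $\gamma_1,\dots,\gamma_n$, so
that $\pi_1Z=H$. Among all generating tuples of this kind for $H^*$, and all
choices of the $g_j$, $v_0$ and $Z$, take one for which $Z$ has fewest edges.

We claim that no edge $d$ is traversed exactly once by $\gamma_1,\dots,\gamma_n$.
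Suppose that there is such an edge.

Assume first that $\gamma_n$ is closed in the graph $Z$. Then $d$ does not separate
$Z$, so it lies on some $\gamma_j$ with $j<n$. Hence $\gamma_n$ lies in $Z-d$,
whose fundamental group $H'$ is generated by $n-2$ conjugates of $R$. Taking
$g_nv_0$ as base point, we find $g\in H'$ such that $g^{-1}R_n$ fixes $g_nv_0$.
This element is nontrivial, since $R_n\notin H$. So $\langle H',R_n\rangle$ is not
good, contrary to the choice of $n$.

Assume next that the ends of $\gamma_n$ are distinct, and identify them to form a
graph $\widehat Z$. Its fundamental group is the abstract free product
$H*\langle R_n\rangle$, which maps onto $H^*$, and its universal cover maps
equivariantly to $T$. Let $\gamma_j$ be the path through $d$. By the second
remark, the image $H'$ of $\pi_1(\widehat Z-d)$ in $G$ is generated by $n-1$
conjugates of $R$. Together with the element read by $\gamma_j$, they generate
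$H^*$.

Detach $d$ from one of its ends, obtaining a graph $Z'$ in which $\gamma_j$ is an
open path. The image of $Z'$ in $H'\backslash T$ is one of the subgraphs over which
we minimized. So $Z'\to H'\backslash T$ is injective on edges. This is true for
either end of $d$, and each vertex of $\widehat Z$ is left intact by one of the
two choices. The map from the universal cover of $\widehat Z$ to $T$ is therefore
locally injective, and so is an embedding. Hence $H^*$ is freely generated by
$R_1,\dots,R_n$ and acts freely on a subtree. This makes $H^*$ good, and the
contradiction proves the claim.

The cosets $Hg_jV^k$ with $j<n$ form a set $S_0$ of $m(n-1)$ elements, because
members of a basis are not proper powers and are not conjugate to one another. The
$\langle V\rangle$-orbit of $Hg_n$ is disjoint from $S_0$, since $R_n\notin H$. If
this orbit is infinite, put
\[
S(x)=S_0\cup\{Hg_nV^k: V^kx\in[v_0,Rv_0]\}.
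\]
This is a system with $N=mn$ and $\varepsilon=1$, and the claim gives $f=0$. Its
graph $Y$ is a nonempty subgraph of $Z$, so $\xi(Y)\le n-2$. This contradicts the
hypothesis.

If the orbit is finite, let $S$ be its union with $S_0$. The orbit gives a closed
path that contains every edge of $\gamma_n$. So by the claim, no edge of
$\gamma_1,\dots,\gamma_{n-1}$ is free. Any other edge separates $H\backslash T$,
and so is not free either. Thus $f=\varepsilon=0$, $N>m(n-1)$ and $\xi(Y)\le n-2$,
which is again a contradiction. So the factors embed.

Finally, suppose that $V^k\in\ncl R$ with $0<k<m$. Take a good subgroup of least
rank $n$ that contains a conjugate of $V^k$. Its basis and this conjugate give a
system with $\varepsilon=0$, $N>mn$ and $\xi(Y)\le n-1$. The two remarks and the
choice of $n$ show that $f=0$. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
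The set $S=\{HV^k: k\in\mathbf Z\}$ is a system of degree $m$ and defect $0$. If it
had a free edge, then $\langle V^m\rangle$ would be a free factor of $H$. So $f=0$.
The fundamental group of $Y$ is a free factor of $H$, so Grushko's theorem gives
$\xi(Y)\le r-1$. The three assertions now follow from Lemma \ref{arcs},
(\ref{bounds}.\ref{weak}) and (\ref{bounds}.\ref{sharp}), respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frei}]
Elements of length at most one satisfy (E1), and proper powers of greater length
satisfy (E2). So $V$ is indivisible. By (\ref{bounds}.\ref{sharp}), Lemma
\ref{open} applies with $m=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gordon}]
By grouping factors we may suppose that there are three. Among all counterexamples
$G_1*G_2*G_3=\ncl V$, choose one with $|V|$ least. The image of $V$ in each factor
is nontrivial, so (E1) fails. By Theorem \ref{frei}, (E2) holds. We may therefore
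take the relator to be $W(U)$, with $W\in G_1*\langle z\rangle$ and
$|U|\le|V|-2$. Let $k$ be the exponent sum of $z$ in $W$, and let $U_0$ be the
image of $U$ in $G_2*G_3$.

The element $U_0^k$ normally generates $G_2*G_3$. So $k\ne0$, and $U_0$ is not
conjugate into a factor. If $|k|\ge2$, then $U_0^k$ is conjugate to a proper power
of an indivisible element. By Lemma \ref{open}, with $\sigma=1$, the factor $G_2$
would then embed in the trivial group. So $|k|=1$.

By Lemma \ref{uni}, the group $\widehat G_1=(G_1*\langle z\rangle)/\ncl W$ is
nontrivial and torsion-free. But
\[
(\widehat G_1*G_2*G_3)/\ncl{Uz^{-1}}\cong(G_1*G_2*G_3)/\ncl{W(U)}=1,
\]
and $|Uz^{-1}|\le|U|+1<|V|$. This contradicts the choice of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coherent}]
The factors embed in $\overline G=G/\ncl{V^m}$, and $V$ has order $m$ there. For
$m\ge2\sigma$ this is Lemma \ref{open}, and for $m\ge7$ it is contained in
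\cite{Howie89}. For a line $\lambda=g\ell$, write $R_\lambda=gV^mg^{-1}$.

Let $\overline H\le\overline G$ be generated by $r$ elements. Lift these to
generators of a subgroup $H_0\le G$, and choose an $H_0$-invariant subtree $T_0$
with finite quotient. Let $H$ range over the directed family of subgroups generated
by $H_0$ and finitely many of the $R_\lambda$. Put
\[
\Delta_H=H/\ncl{R_\lambda:R_\lambda\in H}.
\]
Each $\Delta_H$ is generated by the image of $H_0$, and $\overline H$ is the direct
limit of these groups.

Among the lines with $R_\lambda\in H$, take the largest set in which every edge of
every line lies on a second line of the set or in $HT_0$. Let $T_H$ be the
component containing $T_0$ of the union of these lines with $HT_0$. Let $K_H$ be
the stabilizer of $T_H$ in $H$, and let $\cL_H$ consist of the chosen lines that
lie in $T_H$. All three increase with $H$. We claim that
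\begin{equation}\label{present}
\Delta_H=K_H/\ncl{R_\lambda:\lambda\in\cL_H}.
\end{equation}

To see this, present $\Delta_H$ by a finite subgraph of $H\backslash T$ that
contains the image of $T_0$, with one relator for each of the finitely many orbits
of lines with $R_\lambda\in H$. If one of the corresponding closed paths has a free
edge outside the image of $T_0$, delete that edge and that relator. This splits off
a cyclic free factor, which is trivial because $H_0$ maps into the other factor.
Repeat as long as possible. Then delete the edges that lie neither on a remaining
path nor in the image of $T_0$, and keep only the component containing that image.
For the same reason, the group is unchanged. What remains is (\ref{present}).

If $\cL_H$ is nonempty, it defines a system over $K_H$ with defect $0$. Let $N$ be
its degree. It has $f\le f_0$, where $f_0$ is the number of edges of
$H_0\backslash T_0$. We bound $N$ by a count of cocycles, as in Peterson and Thom
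\cite{PT}.

The cocycles $K_H\to\ell^2(\Delta_H)$ that are inner on each vertex group form a
module of von Neumann dimension $\xi(K_H\backslash T_H)+1\ge\xi(Y)+1$. Here we use
the fact that the vertex groups embed in $\Delta_H$. Consider an orbit of lines
that contributes $d$ to $N$. Its stabilizer is generated by an element of order
$m/d$ in $\Delta_H$, so vanishing on its relator is a condition of dimension at
most $d/m$. The cocycles that satisfy all these conditions are cocycles of the
$r$-generator group $\Delta_H$, and so have dimension at most $r$. Hence
\[
\xi(Y)-N/m\le r-1.
\]
If $m\ge7$, the left side is at least $N/42-f_0/6$, by Lemma \ref{arcs}. If
$m\ge2\sigma$, it is at least $(N/\tau-f_0)/(2\sigma)$, by
(\ref{bounds}.\ref{weak}). In either case $N$ is bounded independently of $H$.

It follows that $K=\bigcup K_H$ has finitely many orbits on $\bigcup\cL_H$, and
acts on the tree $\bigcup T_H$ with finite quotient. By (\ref{present}),
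$\overline H$ is the quotient of $K=F*A_1*\dots*A_k$ by finitely many relators.
Here $F$ is free of finite rank, and each $A_j$ is conjugate into a factor of $G$
and embeds in $\overline H$.

Let $A_j'\le A_j$ be generated by the letters of $A_j$ that occur in these relators
or in the generators of $H_0$. Then $\overline H$ is an amalgam
$\overline H'*_{A_j'}A_j$, with all $r$ generators in $\overline H'$. So
$A_j=A_j'$. Each $A_j$ is thus finitely generated, and therefore finitely
presented. Hence $\overline H$ is finitely presented.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} G. Baumslag and A. Steinberg, {\em Residual nilpotence and relations
in free groups}, Bull. Amer. Math. Soc. {\bf 70} (1964), 283--284.

\bibitem{BK} V. Yu. Bereznyuk and A. A. Klyachko, {\em Commutator length of powers
in free products of groups}, arXiv:2008.02861.

\bibitem{Br} S. D. Brodski\u{\i}, {\em Equations over groups, and groups with one
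defining relation}, Siberian Math. J. {\bf 25} (1984), 235--251.

\bibitem{Chen} L. Chen, {\em Spectral gap of scl in free products}, Proc. Amer.
Math. Soc. {\bf 146} (2018), 3143--3151.

\bibitem{CL} L. Chen and Y. Lodha, {\em The Wiegold problem and free products of
left-orderable groups}, preprint, 2025.

\bibitem{CER} L. P. Comerford, Jr., C. C. Edmunds and G. Rosenberger,
{\em Commutators as powers in free products of groups}, Proc. Amer. Math. Soc.
{\bf 122} (1994), 47--52.

\bibitem{DI} W. Dicks and S. V. Ivanov, {\em On the intersection of free subgroups
in free products of groups}, Math. Proc. Cambridge Philos. Soc. {\bf 144} (2008),
511--534.

\bibitem{DH} A. J. Duncan and J. Howie, {\em The genus problem for one-relator
products of locally indicable groups}, Math. Z. {\bf 208} (1991), 225--237.

\bibitem{FR} M. Forester and C. Rourke, {\em Diagrams and the second homotopy
group}, Comm. Anal. Geom. {\bf 13} (2005), 801--820.

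\bibitem{Gordon} C. McA. Gordon, {\em Dehn surgery and satellite knots}, Trans.
Amer. Math. Soc. {\bf 275} (1983), 687--708.

\bibitem{HW} J. Helfer and D. T. Wise, {\em Counting cycles in labeled graphs: the
nonpositive immersion property for one-relator groups}, Int. Math. Res. Not.
(2016), 2813--2827.

\bibitem{Howie81} J. Howie, {\em On pairs of $2$-complexes and systems of equations
over groups}, J. Reine Angew. Math. {\bf 324} (1981), 165--174.

\bibitem{Howie89} J. Howie, {\em The quotient of a free product of groups by a
single high-powered relator. I. Pictures. Fifth and higher powers}, Proc. London
Math. Soc. {\bf 59} (1989), 507--540.

\bibitem{Howie02} J. Howie, {\em A proof of the Scott--Wiegold conjecture on free
products of cyclic groups}, J. Pure Appl. Algebra {\bf 173} (2002), 167--176.

\bibitem{HS} J. Howie and H. Short, {\em Coherence and one-relator products of
locally indicable groups}, preprint.

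\bibitem{IK} S. V. Ivanov and A. A. Klyachko, {\em Quasiperiodic and mixed
commutator factorizations in free products of groups}, arXiv:1702.01379.

\bibitem{JL} A. Jaikin-Zapirain and M. Linton, {\em On the coherence of one-relator
groups and their group algebras}, Ann. of Math. {\bf 201} (2025).

\bibitem{Kl} A. A. Klyachko, {\em A funny property of sphere and equations over
groups}, Comm. Algebra {\bf 21} (1993), 2555--2575.

\bibitem{LW17} L. Louder and H. Wilton, {\em Stackings and the $W$-cycles
conjecture}, Canad. Math. Bull. {\bf 60} (2017), 604--612.

\bibitem{LW20} L. Louder and H. Wilton, {\em One-relator groups with torsion are
coherent}, Math. Res. Lett. {\bf 27} (2020), 1499--1511.

\bibitem{MPW} E. Mart\'{\i}nez-Pedroza and D. T. Wise, {\em Local quasiconvexity of
groups acting on small cancellation complexes}, J. Pure Appl. Algebra {\bf 215}
(2011), 2396--2405.

\bibitem{Nar} H. Narayanan, {\em The principal lattice of partitions of a
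submodular function}, Linear Algebra Appl. {\bf 144} (1991), 179--216.

\bibitem{OpenAI} OpenAI, {\em The Kervaire theorem for groups}, preprint, 2026,
github.com/openai/math.

\bibitem{PT} J. Peterson and A. Thom, {\em Group cocycles and the ring of
affiliated operators}, Invent. Math. {\bf 185} (2011), 561--592.

\bibitem{ST} Y. Shomroni and N. Ta Shma, {\em Probabilistic Hanna Neumann
conjectures}, arXiv:2601.00053.

\bibitem{Wise} D. T. Wise, {\em Coherence, local indicability and nonpositive
immersions}, J. Inst. Math. Jussieu {\bf 21} (2022), 659--674.

\end{thebibliography}

\end{document}
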